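\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Ham}{{\rm Ham}}
\newcommand{\tHam}{\widetilde{\rm Ham}}
\newcommand{\End}{{\rm End}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\val}{{\rm val}}
\newcommand{\id}{{\rm id}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\p}{\partial}
\newcommand{\tphi}{\tilde\phi}
\newcommand{\tpsi}{\tilde\psi}
\newcommand{\head}[1]{\bigskip\noindent{\large\bf #1}\par\nobreak\medskip}
\newcommand{\stmt}[2]{\medskip\noindent{\bf #1.}\ {\sl #2}\par\medskip}
\newcommand{\pf}[1]{\noindent{\bf Proof#1:\ }}
\newcommand{\QED}{\hfill$\Box$\par\medskip}
\newcommand{\rf}[1]{\par\smallskip\noindent[#1]\ }

\begin{document}

\title{Hamiltonian loops, spectral invariants\\ and Hofer's diameter}
\author{Claude}
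\date{Autonomous unpublished manuscript}
\maketitle

\head{\S1. Main results}

Let $(M,\om)$ be a closed connected symplectic manifold of dimension $2n$, and let $\Ham$ be its group of Hamiltonian diffeomorphisms. The Hofer norm of $\phi\in\Ham$ is
$$
\|\phi\|=\inf\int_0^1(\max H_s-\min H_s)\,ds,
$$
where $H$ runs over the Hamiltonians with time-one map $\phi$. It is conjectured that this norm is unbounded for every $M$; see [MS, Chapter 14].

On the universal cover $\tHam$ the analogous statement is a theorem of Ostrover [Os1]. He found flows along which the spectral invariants, which bound the lengths of paths from below, grow linearly. To pass to $\Ham$ one must exclude that these paths can be shortened by composing them with loops. This is so if the spectral invariants {\it descend} to $\Ham$, that is, depend only on the endpoint of a path. They descend when $[\om]$ and $c_1$ vanish on $\pi_2(M)$ (Schwarz [Sc]), but not when $M=S^2$.

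Let us call $(M,\om)$ {\it non-positive} if its three-point genus zero Gromov--Witten invariants vanish in all classes $\beta$ with $c_1(\beta)>0$. When $c_1$ does not vanish on $\pi_2(M)$, write $N$ for the positive generator of $c_1(\pi_2(M))$.

\stmt{Theorem 1.A}{If $(M,\om)$ is non-positive, then all its spectral invariants descend to $\Ham$.}

\stmt{Theorem 1.B}{If $(M,\om)$ is non-positive, or if $N\ge n+1$, then $\Ham$ has infinite Hofer diameter. More precisely, let $F:M\to\R$ be a smooth function with displaceable support, mean value $\bar F$ and flow $\phi_s$. Then
$$
\|\phi_s\|\ge|s\bar F|\qquad\hbox{for all }s\in\R.
$$}

The non-positive manifolds include:

\smallskip
\noindent (a) all symplectic Calabi--Yau manifolds, meaning that $c_1=0$ on $\pi_2(M)$;

\noindent (b) all negatively monotone manifolds;

\noindent (c) all compact K\"ahler manifolds with nef canonical bundle, with any symplectic form that is deformation equivalent to a K\"ahler form;

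\noindent (d) all manifolds whose quantum product is undeformed.
\smallskip

Infinite diameter is known for surfaces ([LM], [P]), for symplectically aspherical manifolds ([Sc], [Os1]), for $\C P^n$ and other manifolds with a Calabi quasimorphism on $\Ham$ ([EP]), and for manifolds carrying a nonconstant autonomous Hamiltonian whose contractible periodic orbits are all constant ([U2]).

The closest earlier work is McDuff's paper [M3], which reduces the descent problem to a question about Seidel elements and deduces infinite diameter from descent. She proved that the spectral invariants, or their asymptotic versions, descend when the quantum product is undeformed and $H_2(M)$ has rank greater than one, and when $N\ge n+1$ and the even cohomology is generated by $H^2$. She also treated some further cases, chiefly under a condition on the subring generated by $H^2$; see also Branson [Br]. Our theorems make no assumption on the cohomology ring. As far as we know, both were open in each of the cases (a), (b) and (c). We do not prove the conjecture for arbitrary $M$; see \S6.

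The method comes from Lalonde--McDuff--Polterovich [LMP]. Following Seidel [Se], they consider the operator that counts holomorphic sections of the fibration $P\to S^2$ defined by a loop. From its invertibility they deduce that the rational homology of the fiber injects into that of $P$. We use invertibility to take a {\it logarithm}. By counting curves of all degrees over the base, we extend Seidel's map to an operator that commutes with the quantum connection of $P$. Its logarithm satisfies a linear differential equation in the variable that records area. When $M$ is non-positive, this equation excludes sections of negative area from the Seidel element.

In \S2 we reduce both theorems to a statement about loops, and give a further application. In \S3 this statement is translated into one about fibrations. The differential equation is derived in \S4, and \S5 completes the proofs. The scope of the results is discussed in \S6.

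\head{\S2. Spectral invariants and Hofer's norm}

Let $\La$ be the field of series $\sum a_it^{\kappa_i}$ with $a_i,\kappa_i\in\R$ and $\kappa_i\to+\infty$. Let $\La_0$ be the subring of series with no negative exponents. If $W$ is a finite-dimensional real vector space and $0\ne x\in W\otimes\La$, then $\val(x)$ denotes the least exponent occurring in $x$. The quantum product on $H^*(M;\R)\otimes\La$ is defined by\footnote{We omit the Novikov variable that records $c_1(\beta)$. On homogeneous elements its exponent is determined by the degree, and it does not affect valuations.}
$$
\int_M(a*b)\,c=\sum_\beta\langle a,b,c\rangle^M_\beta\;t^{\om(\beta)}.
$$
Its structure constants lie in $\La_0$, and their constant terms give the cup product.

For each nonzero $a\in H^*(M;\R)\otimes\La$ there is a spectral invariant $c(a,\cdot):\tHam\to\R$, associated to the Poincar\'e dual of $a$. Hamiltonians are normalized to have zero mean. We need the following properties; see [O1], [O2], [FOOO] and the summary in [M3, \S2].

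\smallskip
\noindent (C1) $c(1,\id)=0$, and $c(a,\tphi_H)-c(a,\tphi_K)\le\int_0^1\max(H_s-K_s)\,ds$.

\smallskip
\noindent (C2) $c(a*b,\tphi\tpsi)\le c(a,\tphi)+c(b,\tpsi)$ whenever $a*b\neq0$.

\smallskip
\noindent (C3) $c(1,\tphi)+c(1,\tphi^{-1})>0$ unless the endpoint of $\tphi$ is the identity.

\smallskip
\noindent (C4) If $F$ is as in 1.B and $\tphi_s\in\tHam$ is its flow, then $c(1,\tphi_s)+s\bar F$ is a bounded function of $s\in\R$.
\smallskip

Property (C4) is Ostrover's, and we recall the reason for it. Choose a nondegenerate $\tpsi$ whose endpoint $\psi$ displaces the support of $F$. Then $\psi\phi_s$ has the same fixed points as $\psi$ and agrees with $\psi$ near them. The action spectrum of $\tpsi\tphi_s$ is that of $\tpsi$ translated by $-s\bar F$. This spectrum is countable, and it contains $c(1,\tpsi\tphi_s)$ by [U1]. So the continuous function $c(1,\tpsi\tphi_s)+s\bar F$ is constant, and (C2) gives (C4).

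We regard $\pi_1(\Ham)$ as a central subgroup of $\tHam$.

\stmt{Lemma 2.A}{Suppose that for some integer $p\ge1$ we have $c(1,\ga^p)=0$ for all $\ga\in\pi_1(\Ham)$. Then the conclusion of 1.B holds. If $p=1$, then the conclusion of 1.A holds as well.}

\pf{} By (C2), $c(a,\tphi\ga^p)\le c(a,\tphi)$. Applying this to $\ga^{-1}$ and $\tphi\ga^p$ gives the opposite inequality. Thus
$$
c(a,\tphi\ga^p)=c(a,\tphi),
$$
which proves the last assertion.

By (C1) and (C2) the asymptotic invariant $\bar c(\tphi)=\lim_{k\to\infty}c(1,\tphi^k)/k$ exists and is at most $c(1,\tphi)$. Letting $k$ run over multiples of $p$ we see that $\bar c(\tphi\ga)=\bar c(\tphi)$. So $\bar c$ is a function on $\Ham$. A Hamiltonian of zero mean has $\min H_s\le0$, and hence $\bar c(\phi)\le\|\phi\|$ by (C1). Finally $\bar c(\phi_{\pm s})=\mp s\bar F$ by (C4), while $\|\phi_s\|=\|\phi_{-s}\|$. Functions $F$ with $\bar F\neq 0$ exist because small balls are displaceable. \QED

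Theorem 1.A also bears on a question from [M2]. Let $\rho^+(\phi)$ be the infimum of $\int_0^1\max H_s\,ds$ over all normalized Hamiltonians with time-one map $\phi$. The {\it area pseudonorm} is $\rho^+(\phi)+\rho^+(\phi^{-1})$. Its two terms may be computed along non-homotopic paths, and for this reason it is not known to be nondegenerate in general.

\stmt{Corollary 2.B}{The area pseudonorm of a non-positive manifold is nondegenerate.}

\pf{} By 1.A and (C1) we have $c(1,\tphi)\le\rho^+(\phi)$ for every lift $\tphi$ of $\phi$. Now use (C3). \QED

\head{\S3. Hamiltonian fibrations over $S^2$}

A loop $\ga\in\pi_1(\Ham)$ is the clutching function of a fibration $P=P_\ga\to S^2$. Let $\iota:M\to P$ be the inclusion of a fiber and put $r=\iota^*$. Write $\iota_!$ for the push-forward in cohomology, so that $\int_Pv\,\iota_!a=\int_Mr(v)\,a$.

There are two distinguished classes in $H^2(P;\R)$. One is $\eps=\iota_!1$, the pull-back of the generator of $H^2(S^2)$. The other is the {\it coupling class} $u$, characterized by
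$$
r(u)=[\om],\qquad u^{n+1}=0.
$$
For large $b$ the class $u+b\eps$ contains a symplectic form compatible with the fibration. We use the genus zero Gromov--Witten invariants of this form, and take homology classes modulo torsion. These invariants satisfy the dimension, divisor and associativity axioms ([FO]; see also [H]). The following three facts go back to [Se] and [LMP], and were proved for all closed $M$ by McDuff [M1].

\smallskip
\noindent (F1) The map $r$ is onto. Hence, by the Leray--Hirsch theorem, $H^*(P;\R)$ is a free module over $\R[\eps]/(\eps^2)$ and $\ker r=\eps H^*(P;\R)$.

\smallskip
\noindent (F2) A class $\beta$ with a nonzero invariant has $\eps(\beta)\ge0$. If $\eps(\beta)=0$, then $\beta=\iota_*\beta'$ for some $\beta'\in H_2(M)$. For all $\beta'$,
$$
\langle v,w,\iota_!a\rangle^P_{\iota_*\beta'}=\langle r(v),r(w),a\rangle^M_{\beta'}.
$$

\noindent (F3) Define the {\it Seidel element} $S(\ga)\in H^{\rm ev}(M;\R)\otimes\La$ by
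$$
\int_MS(\ga)\,a=\sum_{\eps(\sigma)=1}\langle\eps,\iota_!a\rangle^P_\sigma\;t^{u(\sigma)}.
$$
Then $S$ is a homomorphism from $\pi_1(\Ham)$ to the group of units for $*$.
\smallskip

The link with \S2 is the formula
\begin{equation}\label{link}
c(1,\ga)=-\val\,S(\ga^{\pm1})\qquad\hbox{for }\ga\in\pi_1(\Ham),
\end{equation}
for which see [M3, \S2]. The sign depends only on the conventions for clutching, and is immaterial because we consider all loops at once. By (\ref{link}) and Lemma 2.A, Theorems 1.A and 1.B follow from the next statement.

\stmt{Theorem 3.A}{Let $\ga\in\pi_1(\Ham)$.

\noindent {\rm (i)} If $M$ is non-positive, then $\val\,S(\ga)=0$.

\noindent {\rm (ii)} If $N\ge n+1$, then $\val\,S(\ga^N)=0$.}

Thus in case (i) the sections with $u(\sigma)<0$ contribute nothing to $S(\ga)$, while those with $u(\sigma)=0$ do contribute. Observe that $u$ is normalized by a purely topological condition, so the proof has to relate the areas of sections to the cup product of $P$.

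From now on only even cohomology is needed. Put $H=H^{\rm ev}(M;\R)$ and $H_P=H^{\rm ev}(P;\R)$. We introduce a variable $Q$ for the degree over the base, and define the quantum product of $P$ by
$$
\int_P(v*w)\,v'=\sum_\beta\langle v,w,v'\rangle^P_\beta\;Q^{\eps(\beta)}\,t^{u(\beta)}.
$$
By Gromov compactness the coefficient of each $Q^d$ lies in $\La$. So $*$ is a commutative and associative product on $(H_P\otimes\La)[[Q]]$. Let $*_0$ be the product on $H_P\otimes\La$ obtained by setting $Q=0$. Its structure constants lie in $\La_0$ and their constant terms give the cup product, because $u$ is positive on the nonconstant curves in a fiber. Let
$$
R:(H_P\otimes\La)[[Q]]\to H\otimes\La
$$
be the map that sets $Q=0$ and then applies $r$.

\stmt{Lemma 3.B}{The map $R$ is a ring homomorphism, and $\eps*_0v=\eps v$ for all $v$. In particular $\eps*\eps=Q\theta$ for some $\theta\in(H_P\otimes\La)[[Q]]$. Moreover $R(\theta)=S(\ga)$.}

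\pf{} The first assertion is (F2). By the divisor axiom, the term of $\eps*v$ in a class $\beta\ne0$ has the factor $\eps(\beta)$, which gives the second. Since $\eps^2=0$, the element $\theta$ exists. Finally
$$
\int_MR(\theta)\,a=\sum_{\eps(\sigma)=1}\langle\eps,\eps,\iota_!a\rangle^P_\sigma\,t^{u(\sigma)}=\int_MS(\ga)\,a,
$$
again by the divisor axiom. \QED

By (F1) we may choose a degree-preserving linear map $\ell:H\to H_P$ with $r\ell=\id$, and then $H_P=\ell(H)\oplus\eps\ell(H)$. Let $A\in\End(H)\otimes\La_0$ be quantum multiplication by $[\om]$. By 3.B there is a unique $B\in\End(H)\otimes\La_0$ with
\begin{equation}\label{defB}
u*_0\ell(a)=\ell(Aa)+\eps\,\ell(Ba)\qquad(a\in H).
\end{equation}
The important point is that $B$ counts only curves in the fibers, and so involves no negative powers of $t$.

\head{\S4. The logarithm of Seidel's map}

Write $S=S(\ga)$. In this section $M$ is arbitrary, but we assume that
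\begin{equation}\label{unip}
S=\la(1+x),\qquad 0\neq\la\in\La,\qquad x\hbox{ nilpotent for }*.
\end{equation}
Let $\p=t\,d/dt$. This is a derivation of $\La$, and we apply it to vectors and matrices coefficient by coefficient. Put $\mu=\p\la/\la$. Then $\mu\in\La_0$, and the constant term of $\mu$ is $\val\,\la$.

\stmt{Proposition 4.A}{Under the assumption {\rm (\ref{unip})} there is a formal series $k=\sum_{m\ge0}k_mz^m$, with $k_m\in\End(H)\otimes\La$, such that
\begin{equation}\label{ode}
z\,\p k+[A,k]=z\,(B-\mu)
\end{equation}
and $k_0$ is quantum multiplication by $\log(1+x)$.}

To construct $k$, consider the module $V=(H_P\otimes\La)[[Q,z]]$. Let $V_m$ consist of the series whose monomials have total degree at least $m$ in $Q$ and $z$. The quantum connection of $P$ in the directions $\eps$ and $u$ is given by the operators
$$
D=zQ\frac{\p}{\p Q}+\eps*\ ,\qquad\nabla=z\p+u*\ .
$$
Both preserve every $V_m$. They commute: the operators $\eps*$ and $u*$ commute, and by the divisor axiom
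$$
Q\frac{\p}{\p Q}(u*)=\p(\eps*).
$$
We also have $DQ=Q(D+z)$ and $\nabla Q=Q\nabla$.

Modulo $Q$ the operator $D$ is cup product with $\eps$, so $D^2V\subset QV$. We can therefore define a $\La[[z]]$-linear operator
$$
T=Q^{-1}D^2:V\to V.
$$
Modulo $z$ it is quantum multiplication by $\theta$. By 3.B it is thus an extension of Seidel's map.

\stmt{Lemma 4.B}{We have $[T,\nabla]=0$ and $[T,D]=zT$. Further, $T$ preserves every $V_m$, and $T-\la$ is nilpotent on every $V/V_m$.}

\pf{} The first relation holds because $\nabla$ commutes with $D$ and $Q$. For the second, $QTD=D^3=DQT=Q(D+z)T$, and we may cancel $Q$.

For $v\in H_P\otimes\La$ we have $Tv=\theta*v+z\frac{\p}{\p Q}(\eps*v)$, and for $j\ge1$
$$
T(Q^jv)=Q^{j-1}(D+jz)^2v=Q^jTv+2jzQ^{j-1}Dv+j^2z^2Q^{j-1}v.
$$
Hence $T$ preserves $V_m$. On $V_m/V_{m+1}$, the space of homogeneous polynomials of degree $m$ in $Q$ and $z$ with coefficients in $H_P\otimes\La$, it acts by
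$$
(\theta_0\,*_0)+2z\eps\frac{\p}{\p Q},\qquad\hbox{where }\theta_0=\theta|_{Q=0}.
$$
The two summands commute, and the second has square zero. Since $r(\theta_0-\la)=\la x$ is nilpotent, some $*_0$-power of $\theta_0-\la$ lies in $\ker r$. This ideal consists of the multiples of $\eps$, so its square is zero by 3.B. Thus $\theta_0-\la$ is nilpotent for $*_0$. It follows that $T-\la$ is nilpotent on each $V_m/V_{m+1}$, and so on each $V/V_m$. \QED

\pf{ of 4.A} Put $X=\la^{-1}T-1$. By 4.B the operator $T$ is invertible, and
$$
L=\log(1+X)=\sum_{j\ge1}\frac{(-1)^{j-1}}{j}X^j
$$
is a well-defined $\La[[z]]$-linear operator on $V$, the sum being finite on each $V/V_m$. Also by 4.B,
$$
[X,D]=z(1+X),\qquad[\nabla,X]=-z\mu(1+X).
$$
Both commutators commute with $X$. Therefore $[X^j,D]=jzX^{j-1}(1+X)$, and similarly for $\nabla$. Summing over $j$ we find
\begin{equation}\label{comm}
[L,D]=z,\qquad[\nabla,L]=-z\mu.
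\end{equation}

Extend $R$ to a map $V\to(H\otimes\La)[[z]]$ that is linear in $z$. By 3.B,
$$
RD=0,\qquad R\nabla=(z\p+A)R.
$$
Now $Q=D^2T^{-1}$, so (\ref{comm}) gives $LQ=(D^2L+2zD)T^{-1}$. Hence
\begin{equation}\label{kill}
RLQ=0.
\end{equation}
In other words, $RLv$ depends only on $v$ modulo $Q$. For $v\in H_P\otimes\La$ we have $\eps v\equiv Dv$ modulo $Q$, and so
\begin{equation}\label{epsv}
RL(\eps v)=RLDv=R(DL+z)v=z\,r(v).
\end{equation}

Define $k=RL\ell$. For $a\in H$ we have $\nabla\ell(a)=u*\ell(a)$. So by (\ref{defB}), (\ref{kill}) and (\ref{epsv}),
$$
RL\nabla\ell(a)=kAa+zBa.
$$
On the other hand,
$$
R\nabla L\ell(a)=z(\p k)a+Aka.
$$
By (\ref{comm}) the second expression minus the first equals $-z\mu a$. This is (\ref{ode}). Finally, modulo $z$ the operator $L$ is multiplication by $\log(\theta/\la)$, which $R$ maps to $\log(S/\la)=\log(1+x)$. \QED

\noindent{\bf Remark 4.C.} When $\ga$ is a circle action, the rotation of the base lifts to $P$. In the algebraic setting, counting sections equivariantly then gives the shift operator of [OP] and [BMO], which commutes with the quantum connection; see Iritani [I1]. For a general loop no such lift is available, and $T$ serves as a substitute. The relation $[T,D]=zT$ is that of a shift operator, with $D$ in the role of the equivariant parameter. This exchange of equivariant parameters and differential operators is familiar from [I2].

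\head{\S5. The areas of sections}

We first check that 4.A applies in both cases of 3.A.

In case (i), the $\beta$-term of $a*b$ has degree $\deg a+\deg b-2c_1(\beta)$, which is at least $\deg a+\deg b$. So the classes of positive degree span a nilpotent ideal $I\subset H\otimes\La$. Since $S$ is invertible, its component $\la\in H^0\otimes\La$ is nonzero. Thus (\ref{unip}) holds with $x\in I$. Here $A$, $k_0$ and $\p k_0$ all raise degree by at least $2$. In particular $A^{n+1}=0$.

In case (ii), the product is graded modulo $2N$. The element $S(\ga)$ is homogeneous for this grading, because any two sections differ by a sphere in the fiber. Hence $S(\ga^N)=S(\ga)^N$ has degree $0$ modulo $2N$. As $2N>2n$, it is a scalar. We replace $\ga$ by $\ga^N$, so that (\ref{unip}) holds with $x=0$ and $k_0=0$. The $(n+1)$st quantum power of $[\om]$ has degree $2n+2$ modulo $2N$. It is therefore a scalar if $N=n+1$, and zero if $N>n+1$.

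In both cases, then, $A^{n+1}$ is a scalar and
\begin{equation}\label{sand}
A^i(\p k_0)A^{n-i}=0\qquad(0\le i\le n).
\end{equation}

\stmt{Lemma 5.A}{In both cases $\val\,\la=0$.}

\pf{} The coefficient of $z$ in (\ref{ode}) is
$$
\p k_0+[A,k_1]=B-\mu.
$$
Multiply by $A^i$ on the left and by $A^{n-i}$ on the right, and sum over $0\le i\le n$. The commutators add up to $[A^{n+1},k_1]=0$. By (\ref{sand}) we are left with
$$
\sum_{i=0}^nA^iBA^{n-i}=(n+1)\,\mu A^n.
$$
Here $A$, $B$ and $\mu$ have coefficients in $\La_0$. Take constant terms and apply both sides to $1\in H$. Writing $B^0$ for the constant term of $B$, and $\om$ for $[\om]$, we obtain
\begin{equation}\label{class}
\sum_{i=0}^n\om^iB^0(\om^{n-i})=(n+1)(\val\,\la)\,\om^n.
\end{equation}

The constant term of (\ref{defB}) says that $u\,\ell(a)=\ell(\om a)+\eps\ell(B^0a)$ for the cup product. Since $\ell(1)=1$ and $\eps^2=0$, induction gives
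$$
u^{j+1}=\ell(\om^{j+1})+\eps\,\ell\Big(\sum_{i=0}^j\om^iB^0(\om^{j-i})\Big).
$$
Put $j=n$ and use (\ref{class}). We find
$$
u^{n+1}=(n+1)(\val\,\la)\,\eps\ell(\om^n).
$$
But $u^{n+1}=0$, while $\eps\ell(\om^n)\ne0$. \QED

This proves 3.A(ii). For 3.A(i) it remains to control $x$, and here all orders in $z$ are needed. The argument is a version of the classical one that excludes poles for a differential equation with nilpotent residue.

\stmt{Lemma 5.B}{If $M$ is non-positive, then every $k_m$ lies in $\End(H)\otimes\La_0$.}

\pf{} Let $E_w$ be the real span of the operators $z^mf$ with $m\ge0$, $f\in\Hom(H^{2a},H^{2b})$ and $m+b-a=w$. We call $w$ the weight. Each $E_w$ is finite dimensional, $E_w=0$ for $w<-n$, and $E_wE_{w'}\subset E_{w+w'}$. Multiplication by $z$ raises the weight by one. Decompose
$$
k=\sum_{w\ge-n}k^{(w)},\qquad k^{(w)}\in E_w\otimes\La.
$$
Because $M$ is non-positive, $A=\sum_{j\ge1}A^{(j)}$ with $A^{(j)}\in E_j\otimes\La_0$. The constant term of $A^{(1)}$ is cup product with $\om$.

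We show by induction on $w$ that $k^{(w)}\in E_w\otimes\La_0$. The part of weight $w+1$ in (\ref{ode}) is
$$
z\,\p k^{(w)}+[A^{(1)},k^{(w)}]=\big(z(B-\mu)\big)^{(w+1)}-\sum_{j\ge2}[A^{(j)},k^{(w+1-j)}].
$$
By the inductive hypothesis the right side contains no negative powers of $t$. Suppose that the lowest term of $k^{(w)}$ is $t^{-\alpha}f$, with $\alpha>0$ and $0\ne f\in E_w$. Comparing coefficients of $t^{-\alpha}$ gives
$$
[\om,f]=\alpha zf.
$$
Since $\om^{n+1}=0$, the $(2n+1)$st power of the operator $[\om,\cdot\,]$ vanishes. So $(\alpha z)^{2n+1}f=0$, and hence $f=0$. This is a contradiction. \QED

\pf{ of 3.A(i)} By 4.A and 5.B, the element $\log(1+x)=k_0(1)$ lies in $I\cap(H\otimes\La_0)$. This set is closed under $*$ and consists of nilpotent elements. Exponentiating, we see that it contains $x$. Thus $\val(1+x)=0$. Together with 5.A this gives $\val\,S=0$. \QED

\head{\S6. What is proved and what remains open}

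The analytic input consists of the standard axioms for genus zero Gromov--Witten invariants, the properties (C1)--(C4), the facts (F1)--(F3) and formula (\ref{link}). The works cited establish these for all closed symplectic manifolds by virtual cycle methods. No semipositivity or rationality assumption is made, and the arguments of \S4 and \S5 are algebraic.

Non-positivity cannot be dropped from 1.A, even when $N\ge n+1$. For the rotation of a sphere of area one, the Seidel element is $t^{-1/2}[\om]$ up to sign, and its valuation is not zero.

The diameter conjecture for arbitrary $M$ is not settled here. The asymptotic invariant $\bar c$ can itself fail to descend, as it does for the one-point blow-up of $\C P^2$ ([Os2]) and for many small blow-ups ([M3]). For such manifolds the hypothesis of 2.A is false, so a proof of the full conjecture will need a further idea.

\head{References}

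\rf{Br} M. Branson, The action-Maslov homomorphism on monotone symplectic manifolds, {\it Algebr. Geom. Topol.} {\bf 11} (2011), 1077--1096.

\rf{BMO} A. Braverman, D. Maulik and A. Okounkov, Quantum cohomology of the Springer resolution, {\it Adv. Math.} {\bf 227} (2011), 421--458.

\rf{EP} M. Entov and L. Polterovich, Calabi quasimorphism and quantum homology, {\it Int. Math. Res. Not.} (2003), 1635--1676.

\rf{FO} K. Fukaya and K. Ono, Arnold conjecture and Gromov--Witten invariant, {\it Topology} {\bf 38} (1999), 933--1048.

\rf{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, Spectral invariants with bulk, quasi-morphisms and Lagrangian Floer theory, {\it Mem. Amer. Math. Soc.} {\bf 260} (2019).

\rf{H} A. Hirschi, Properties of Gromov--Witten invariants defined via global Kuranishi charts, arXiv:2312.03625.

\rf{I1} H. Iritani, Shift operators and toric mirror theorem, {\it Geom. Topol.} {\bf 21} (2017), 315--343.

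\rf{I2} H. Iritani, Quantum cohomology of blowups, arXiv:2307.13555.

\rf{LM} F. Lalonde and D. McDuff, Hofer's $L^\infty$-geometry: energy and stability of Hamiltonian flows II, {\it Invent. Math.} {\bf 122} (1995), 35--69.

\rf{LMP} F. Lalonde, D. McDuff and L. Polterovich, Topological rigidity of Hamiltonian loops and quantum homology, {\it Invent. Math.} {\bf 135} (1999), 369--385.

\rf{M1} D. McDuff, Quantum homology of fibrations over $S^2$, {\it Internat. J. Math.} {\bf 11} (2000), 665--721.

\rf{M2} D. McDuff, Geometric variants of the Hofer norm, {\it J. Symplectic Geom.} {\bf 1} (2002), 197--252.

\rf{M3} D. McDuff, Monodromy in Hamiltonian Floer theory, {\it Comment. Math. Helv.} {\bf 85} (2010), 95--133.

\rf{MS} D. McDuff and D. Salamon, {\it Introduction to Symplectic Topology}, third edition, Oxford University Press (2017).

\rf{O1} Y.-G. Oh, Construction of spectral invariants of Hamiltonian paths on closed symplectic manifolds, in {\it The Breadth of Symplectic and Poisson Geometry}, Birkh\"auser (2005), 525--570.

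\rf{O2} Y.-G. Oh, Spectral invariants, analysis of the Floer moduli space, and geometry of the Hamiltonian diffeomorphism group, {\it Duke Math. J.} {\bf 130} (2005), 199--295.

\rf{OP} A. Okounkov and R. Pandharipande, The quantum differential equation of the Hilbert scheme of points in the plane, {\it Transform. Groups} {\bf 15} (2010), 965--982.

\rf{Os1} Y. Ostrover, A comparison of Hofer's metrics on Hamiltonian diffeomorphisms and Lagrangian submanifolds, {\it Commun. Contemp. Math.} {\bf 5} (2003), 803--811.

\rf{Os2} Y. Ostrover, Calabi quasi-morphisms for the symplectic ball, {\it Algebr. Geom. Topol.} {\bf 6} (2006), 405--434.

\rf{P} L. Polterovich, Hofer's diameter and Lagrangian intersections, {\it Int. Math. Res. Not.} (1998), 217--223.

\rf{Sc} M. Schwarz, On the action spectrum for closed symplectically aspherical manifolds, {\it Pacific J. Math.} {\bf 193} (2000), 419--461.

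\rf{Se} P. Seidel, $\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings, {\it Geom. Funct. Anal.} {\bf 7} (1997), 1046--1095.

\rf{U1} M. Usher, Spectral numbers in Floer theories, {\it Compos. Math.} {\bf 144} (2008), 1581--1592.

\rf{U2} M. Usher, Hofer's metrics and boundary depth, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 46} (2013), 57--128.

\end{document}
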